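\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lap}{\overline{\Delta}}
\DeclareMathOperator{\supp}{supp}

\title[Entire solutions of Donaldson's equation]{Classification of entire solutions of Donaldson's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the entire solutions of Donaldson's equation $u_{tt}\Delta u-|\nabla u_t|^2=1$ on $\R\times\R^n$, with no assumption on growth or convexity. Up to an explicit symmetry, they correspond to a class of Newtonian potentials on $\R^{n+1}$ whose measures lie over polar subsets of $\R^n$. We determine the optimal gradient growth under which He's conjecture on the form of entire solutions is true. We also show that $C^1$ viscosity solutions are analytic.
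\end{abstract}

\maketitle

\section{Introduction}

Donaldson's equation for a function $u(t,x)$ of $t\in\R$ and $x\in\R^n$ is
\begin{equation}\label{eq}
Q(u):=u_{tt}\,\Delta u-|\nabla u_t|^2=1,
\end{equation}
where $\nabla$ and $\Delta$ act in $x$. The operator was introduced in \cite{D} to describe geodesics in the space of volume forms, and its Dirichlet problem on compact manifolds was studied by Chen and He \cite{CH}. By an \emph{entire solution} we mean a $C^2$ solution on $\R\times\R^n$ with $u_{tt}>0$. This is only a choice of sign, since $u_{tt}$ cannot vanish and $Q(-u)=Q(u)$.

For $n=1$, \eqref{eq} is the real Monge--Amp\`ere equation, and entire solutions are quadratic by J\"orgens' theorem \cite{J}. We assume from now on that $n\ge2$. For $n=2$, \eqref{eq} is the complex Monge--Amp\`ere equation $\det v_{i\bar j}=1$ for $v(\zeta_1,\zeta_2)=4u(\operatorname{Re}\zeta_1,\zeta_2)$.

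\smallskip
The problem of finding all entire solutions goes back to He \cite{H}. He constructed the family
\begin{equation}\label{He}
u=\alpha t^2+h(x)t+g(x),\qquad \alpha>0,\quad \Delta h=0,\quad 2\alpha\Delta g=1+|\nabla h|^2,
\end{equation}
which consists of the solutions with $u_{tt}$ constant, and conjectured that there are no others. He also gave a Liouville argument, which applies when $u_t(\cdot,x)$ maps $\R$ onto $\R$ for every $x$. Warren \cite{W} proved that convex entire solutions are quadratic. He disproved the conjecture in general with the example
\begin{equation}\label{Warren}
u=|x|^2e^t+\tfrac14e^{-t},\qquad n=2.
\end{equation}
Pan and Zhang \cite{PZ} showed that entire solutions which are quadratic in $t$ have the form \eqref{He}. For the complex Monge--Amp\`ere equation, Liouville theorems under quadratic growth conditions were recently proved in \cite{CL,HS}. Hu and Sheng \cite{HS} also showed by an example on $\C^2$ that a quadratic upper bound is not enough. To our knowledge, no description of all entire solutions of \eqref{eq} was available in any dimension $n\ge2$.

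\smallskip
Here we give such a description. Write $X=(z,x)\in\R\times\R^n$. Given a constant $c\ge0$ and nonnegative Radon measures $\nu^\pm$ on $\R^{n+1}$, set $\nu=\nu^++\nu^-$ and
\begin{equation}\label{V}
V(X):=c+\int |X-Y|^{1-n}\,d\nu(Y).
\end{equation}
With the conventions $\sup\emptyset=-\infty$ and $\inf\emptyset=+\infty$, let
\begin{equation}\label{ab}
\begin{gathered}
a(x):=\sup\{z:(z,x)\in\supp\nu^-\},\qquad b(x):=\inf\{z:(z,x)\in\supp\nu^+\},\\
\Omega:=\{(z,x):a(x)<z<b(x)\}.
\end{gathered}
\end{equation}
We call the triple $(c,\nu^+,\nu^-)$ \emph{admissible} if $V\not\equiv\infty$ and there is a continuous function $\gamma$ on $\R^n$ such that
\begin{enumerate}
\item[(A1)] $\supp\nu^-\subset\{z<\gamma(x)\}$ and $\supp\nu^+\subset\{z>\gamma(x)\}$,
\item[(A2)] $\displaystyle\int_{a(x)}^{\gamma(x)}V(z,x)\,dz=\int_{\gamma(x)}^{b(x)}V(z,x)\,dz=\infty$ for every $x\in\R^n$.
\end{enumerate}
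Lemma \ref{lem:test} expresses (A2) directly in terms of $\nu$. For instance, (A2) follows from (A1) if $c>0$ and $\nu$ is a finite sum of point masses.

\begin{thm}[Classification]\label{thm:class}
For every entire solution $u$ of \eqref{eq} there is a unique admissible triple such that $(t,x)\mapsto(u_t,x)$ maps $\R^{n+1}$ onto $\Omega$ and
\begin{equation}\label{main}
\frac1{u_{tt}(t,x)}=V\big(u_t(t,x),\,x\big).
\end{equation}
Every admissible triple arises in this way. Two entire solutions $u,\tilde u$ have the same triple if and only if
\begin{equation}\label{gauge}
\tilde u(t,x)=u(t+h_1(x),x)+h_0(x)
\end{equation}
for some harmonic functions $h_0,h_1$ on $\R^n$.
\end{thm}

The solution is recovered from its triple by integrating twice, solving two Poisson equations on $\R^n$, and taking a Legendre transform in one variable. He's solutions are those with $\nu=0$, and Warren's is $(0,\delta_0,0)$. When $n=2$, Theorem \ref{thm:class} classifies the smooth entire solutions of the complex Monge--Amp\`ere equation on $\C^2$ that are independent of one real variable.

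\smallskip
The next result identifies exactly where the surjectivity used in He's argument can fail. For $n=2$, polar means of zero logarithmic capacity.

\begin{thm}[Exceptional lines]\label{thm:lines}
For an entire solution $u$ of \eqref{eq}, let
$$K(u):=\{x\in\R^n: u_t(\cdot,x)\text{ does not map $\R$ onto }\R\}.$$
A subset of $\R^n$ equals $K(u)$ for some entire solution $u$ if and only if it is a polar $F_\sigma$ set.
\end{thm}

A quadratic bound on $|u|$ does not restore He's conjecture; see \cite{HS} and Remark \ref{rem:ex}. A bound on the growth of $\nabla u$ in the $t$ direction does, and no control of the growth in $x$ is needed. Let
$$L_R(t):=\sup_{|x|\le R}|\nabla u(t,x)|.$$

\begin{thm}[Liouville]\label{thm:liou}
Let $u$ be an entire solution of \eqref{eq}. Suppose that for every $R>0$ and both choices of sign,
$$
\liminf_{t\to\pm\infty}\frac{\log(1+L_R(t))}{|t|}=0\quad\text{if }n=2,\qquad
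\liminf_{t\to\pm\infty}\frac{L_R(t)}{|t|^{\frac{n-1}{n-2}}}=0\quad\text{if }n\ge3.
$$
Then $u$ has the form \eqref{He}.
\end{thm}

The solutions \eqref{He} satisfy $L_R(t)=O(|t|)$, so there is a gap in the possible growth rates. The gap cannot be widened.

\begin{thm}[Sharpness of the growth rates]\label{thm:sharp}
If $n=2$, then for each $\ep>0$ there is an entire solution, not of the form \eqref{He}, with $L_R(t)\le C_Re^{\ep|t|}$ for all $R$. If $n\ge3$, there is an entire solution, not of the form \eqref{He}, with $L_R(t)\le C_R(1+|t|)^{\frac{n-1}{n-2}}$ for all $R$.
\end{thm}

Our last result is local. It shows that the theorems above also apply to $C^1$ viscosity solutions.

\begin{thm}[Regularity]\label{thm:reg}
Let $u$ be a viscosity solution of \eqref{eq} in an open subset of $\R\times\R^n$. Then $u$ is analytic near $(t_0,x_0)$, unless $u(\cdot,x_0)$ is affine on a nontrivial interval with endpoint $t_0$. If $u\in C^1$, then $u$ is analytic everywhere.
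\end{thm}

Lipschitz regularity would not suffice. A variant of B{\l}ocki's example \cite{B}, namely $(x_1^2+x_2^2)^{1/2}\cosh t$, is a viscosity solution. We do not classify such singular entire solutions.

\smallskip
The proofs start from the fact, due to Donaldson \cite{D} and used by He \cite{H}, that the change of variable $z=u_t$ linearizes \eqref{eq}. The Legendre transform $w(z,x)$ of $u$ in $t$ is harmonic, and $w_{zz}=1/u_{tt}$ is a positive harmonic function. For $n=2$ this is the Gibbons--Hawking ansatz \cite{GH} in its Legendre transform form \cite{HKLR}. The difficulty is that the domain of $w$ is unknown. We show that its complement is always polar. The reason is that the old coordinate $t=w_z$ is harmonic and tends to $+\infty$ or $-\infty$ at every boundary point. Consequently $w_{zz}$ extends to a positive superharmonic function on all of space, and the Riesz decomposition takes the place of Liouville's theorem.

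\smallskip
For Theorem \ref{thm:liou}, we average $w_z$ in $z$ near an exceptional line. The average is a potential in $\R^n$, so in the mean it blows up no faster than the fundamental solution. This produces lines very close to the exceptional one on which $u$ has a larger slope, and hence a large gradient. Theorem \ref{thm:reg} follows the scheme used for the special Lagrangian equation by Chen, Shankar and Yuan \cite{CSY} and by Mooney and Shankar \cite{MS}. One shows that the transform preserves both viscosity inequalities, and then uses the strong maximum principle to invert it.

\smallskip
Section \ref{sec:prelim} collects facts about the transform, potentials and viscosity solutions. Theorems \ref{thm:class} and \ref{thm:lines} are proved in Section \ref{sec:class}. Sections \ref{sec:liou}, \ref{sec:sharp} and \ref{sec:reg} contain the proofs of Theorems \ref{thm:liou}, \ref{thm:sharp} and \ref{thm:reg}.

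\section{Preliminaries}\label{sec:prelim}

\subsection{The partial Legendre transform}
We write $\Lap=\partial_z^2+\Delta$ for the Laplacian of $\R^{n+1}$. The following computation is the linearization from \cite{D,H}.

\begin{lem}\label{lem:leg}
Let $u$ be $C^2$, with $u_{tt}>0$, on an open set whose sections $\{x=\mathrm{const}\}$ are intervals. Then $(t,x)\mapsto(z,x)=(u_t,x)$ is a $C^1$ diffeomorphism onto an open set of the same kind. The function $w(z,x)=zt-u(t,x)$ is $C^2$, and
\begin{equation}\label{leg}
w_z=t,\qquad \nabla w=-\nabla u,\qquad w_{zz}=\frac1{u_{tt}},\qquad \Lap w=\frac{1-Q(u)}{u_{tt}}.
\end{equation}
The same transform, applied to $w$, returns $u$.
\end{lem}

\begin{proof}
The map is injective and has Jacobian $u_{tt}>0$. We have $dw=t\,dz-\nabla u\cdot dx$. This gives the first two identities, the $C^2$ regularity, and the last assertion. Differentiating $z=u_t(t(z,x),x)$ gives $t_z=1/u_{tt}$ and $\nabla t=-\nabla u_t/u_{tt}$. Hence $w_{zz}=1/u_{tt}$ and $\Delta w=-\Delta u+|\nabla u_t|^2/u_{tt}$.
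\end{proof}

\subsection{Polar sets and potentials}
We use the following classical facts in $\R^m$, $m\ge2$. See \cite[Chapters 3--5]{AG}, \cite[Chapter III]{L}, and \cite{R} for $m=2$, where the kernel is logarithmic. Superharmonic functions are understood to be not identically $+\infty$.
\begin{enumerate}
\item[(P1)] A superharmonic function on a connected open set is locally integrable, and its Laplacian is a nonpositive Radon measure. The set where it equals $+\infty$ is polar. Two superharmonic functions which agree almost everywhere are equal.
\item[(P2)] Polar sets have measure zero, and countable unions of polar sets are polar. A compact set is non-polar if and only if it carries a probability measure of finite energy.
\item[(P3)] A nonnegative harmonic function on the complement of a closed polar set extends to a nonnegative superharmonic function on $\R^m$.
\item[(P4)] (Riesz) For $m\ge3$, a nonnegative superharmonic function on $\R^m$ can be written uniquely as $c+\int|X-Y|^{2-m}d\nu(Y)$, with $c\ge0$ and $\nu$ a nonnegative Radon measure. Any such expression which is not identically $+\infty$ is superharmonic, and is harmonic off $\supp\nu$.
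\item[(P5)] (Evans) A nonempty compact polar set carries a probability measure whose potential is $+\infty$ at every point of the set.
\end{enumerate}

Let $G(X)=|X|^{1-n}$ on $\R^{n+1}$, and let
$$k(\rho)=\rho^{2-n}\quad(n\ge3),\qquad k(\rho)=\log(1+1/\rho)\quad(n=2),\qquad k(0)=\infty.$$
On bounded sets, $k(|x|)$ differs from the kernel of $\R^n$ by a bounded function. Note that $G(s,x)$ is comparable to $(|s|+|x|)^{1-n}$, and that
\begin{equation}\label{kernel}
C^{-1}k(\rho)\le\int_0^\ell(s+\rho)^{1-n}\,ds\le Ck(\rho)\qquad\text{for }0\le\rho\le R,
\end{equation}
with $C=C(n,\ell,R)$. If $n\ge3$, this also holds with $\ell=R=\infty$.

\subsection{A test for admissibility}
We treat the upper integral in (A2). The lower one is obtained by reflecting in $z$.

\begin{lem}\label{lem:test}
Assume \textup{(A1)}, and that $V$ is not identically $0$ or $\infty$. Fix $x\in\R^n$, and let $I=\int_{\gamma(x)}^{b(x)}V(z,x)\,dz$.
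\begin{enumerate}
\item If $b(x)<\infty$ and $B$ is a sufficiently small ball centered at $(b(x),x)$, then $I=\infty$ if and only if
$$\int_Bk\big(|x'-x|+(z'-b(x))_+\big)\,d\nu(z',x')=\infty.$$
\item If $b(x)=\infty$, and $c>0$ or $n=2$, then $I=\infty$.
\item If $b(x)=\infty$, $c=0$ and $n\ge3$, then $I=\infty$ if and only if
$$\int k\big(|x'-x|+(\gamma(x)-z')_+\big)\,d\nu(z',x')=\infty.$$
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $b=b(x)$, and let $B$ be open with radius $\ep<(b-\gamma(x))/2$. The segment $[\gamma(x),b]\times\{x\}$ meets $\supp\nu$ only at $(b,x)$. So the part of $\nu$ outside $B$ makes a finite contribution to $I$, as does the part of the segment below $b-2\ep$. For $(z',x')\in B$, \eqref{kernel} shows that $\int_{b-2\ep}^bG(z-z',x-x')\,dz$ is comparable to $k(|x'-x|+(z'-b)_+)$. Now apply Tonelli's theorem.

(2) Either $V\ge c>0$, or $n=2$ and $\nu\ne0$. In the second case, $V(X)$ is bounded below by a positive multiple of $(1+|X|)^{-1}$.

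(3) Apply Tonelli's theorem and \eqref{kernel} with $\ell=R=\infty$.
\end{proof}

\subsection{Viscosity solutions}\label{sec:visc}
A continuous function $u$ is a \emph{viscosity solution} of \eqref{eq} if the following hold at the point of contact, for $C^2$ functions $\varphi$.
\begin{itemize}
\item If $\varphi$ touches $u$ from above, then $\varphi_{tt}>0$ and $Q(\varphi)\ge1$.
\item If $\varphi$ touches $u$ from below and $\varphi_{tt}>0$, then $Q(\varphi)\le1$.
\end{itemize}
By minimizing over $s$ and $p$, one sees that the pair of conditions $\varphi_{tt}>0$, $Q(\varphi)\ge1$ is equivalent to
\begin{equation}\label{bellman}
(s^2+|p|^2)\varphi_{tt}+2p\cdot\nabla\varphi_t+\Delta\varphi\ge2s\qquad\text{for all }s>0,\ p\in\R^n.
\end{equation}
Each operator in \eqref{bellman} is linear and elliptic with constant coefficients, so its viscosity subsolutions are distributional subsolutions. Therefore the mollifications $u^\ep$ of a viscosity solution satisfy
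\begin{equation}\label{moll}
u^\ep_{tt}>0,\qquad Q(u^\ep)\ge1.
\end{equation}
In particular, $u$ is convex in $t$.

\section{Proof of Theorem \ref{thm:class} (Classification) and Theorem \ref{thm:lines} (Exceptional lines)}\label{sec:class}

\subsection{The domain of the transform}
Let $u$ be an entire solution. In this subsection and the next, we define $a,b,\Omega$ from $u$ by
$$a(x)=\inf_tu_t(t,x),\qquad b(x)=\sup_tu_t(t,x),\qquad\Omega=\{a(x)<z<b(x)\}.$$
We will see that this agrees with \eqref{ab}. The function $a$ is upper semicontinuous, $b$ is lower semicontinuous, and $a<u_t(0,\cdot)<b$. Hence the complement of $\Omega$ is the union of the disjoint closed sets
$$E^+=\{z\ge b(x)\},\qquad E^-=\{z\le a(x)\}.$$
By Lemma \ref{lem:leg}, the transform $w$ is harmonic on $\Omega$. Define $T=w_z$ on $\Omega$, and $T=\pm\infty$ on $E^\pm$.

\begin{prop}\label{prop:polar}
The function $T$ is superharmonic on $\R^{n+1}\setminus E^-$, and $-T$ is superharmonic on $\R^{n+1}\setminus E^+$. The sets $E^\pm$ are polar.
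\end{prop}

\begin{proof}
The open set $U=\{z>a(x)\}$ is connected, because it is a union of vertical half-lines through the graph of $u_t(0,\cdot)$. For every $M\in\R$ we have
$$\{T>M\}=\{z>u_t(M,x)\},$$
which is open. Thus $T:U\to(-\infty,\infty]$ is lower semicontinuous. It satisfies the super-mean value inequality on small balls centered in $\Omega$, where it is harmonic. It does so trivially on balls centered in $E^+$. Hence $T$ is superharmonic on $U$, and $E^+=\{T=\infty\}$ is polar by (P1). The argument for $-T$ and $E^-$ is the same.
\end{proof}

\subsection{From a solution to a triple}
The function $w_{zz}$ is positive and harmonic on $\Omega$. By Proposition \ref{prop:polar}, (P3) and (P4), it is the restriction of a function $V$ of the form \eqref{V}, with $\supp\nu\subset E^+\cup E^-$. Identity \eqref{main} follows from \eqref{leg}.

Let $\nu^\pm$ be the restriction of $\nu$ to $E^\pm$, and let $\gamma=u_t(0,\cdot)$. Then (A1) holds. Since $T(\cdot,x)$ maps $(a(x),b(x))$ onto $\R$ and $T_z=V$, we have
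\begin{equation}\label{div}
\int_{a(x)}^{\gamma(x)}V\,dz=\int_{\gamma(x)}^{b(x)}V\,dz=\infty.
\end{equation}
If $b(x)<\infty$, then \eqref{div} shows that $V$ is unbounded near $(b(x),x)$. So this point belongs to $\supp\nu$, and hence to $\supp\nu^+$. As $\supp\nu^+\subset E^+$, the function $b$ agrees with the one in \eqref{ab}. The same holds for $a$. Thus \eqref{div} is (A2), and the triple is admissible.

For uniqueness, note that \eqref{main} determines $V$ on $\Omega$, whose complement has measure zero. By (P1) and (P4), it determines $c$ and $\nu$. The measures $\nu^+$ and $\nu^-$ are the parts of $\nu$ above and below $\Omega$.

\subsection{From a triple to a solution}\label{sec:construct}
Let $(c,\nu^+,\nu^-)$ be admissible, and define $a,b,\Omega$ by \eqref{ab}. The supports of $\nu^\pm$ are closed, so (A1) implies that $a<\gamma<b$, that $a$ is upper semicontinuous, and that $b$ is lower semicontinuous. Hence $\Omega$ is open. It misses $\supp\nu$, so $V$ is harmonic on $\Omega$. By (A2), $V\not\equiv0$, and so $V>0$. Replacing $\gamma$ by a smooth function whose graph lies in $\Omega$ does not affect (A1) or (A2), so we assume that $\gamma$ is smooth.

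On $\Omega$, let
$$w_0(z,x)=\int_{\gamma(x)}^z(z-s)V(s,x)\,ds.$$
Then $\partial_z^2\Lap w_0=\Lap V=0$. The vertical sections of $\Omega$ are nonempty intervals, so $\Lap w_0=f_1(x)z+f_0(x)$ with $f_0,f_1\in C^\infty(\R^n)$. The Laplacian maps $C^\infty(\R^n)$ onto itself, so we can solve $\Delta g_i=-f_i$ on $\R^n$. Then
\begin{equation}\label{w}
w=w_0+g_1(x)z+g_0(x)
\end{equation}
is harmonic on $\Omega$, and $w_{zz}=V>0$. By (A2), the function
\begin{equation}\label{t}
t=w_z=\int_{\gamma(x)}^zV(s,x)\,ds+g_1(x)
\end{equation}
maps each vertical section of $\Omega$ onto $\R$. By Lemma \ref{lem:leg}, the transform $u=zt-w$ is an entire solution. The image of $(u_t,x)$ is $\Omega$, and \eqref{main} holds.

\subsection{Solutions with the same triple}
Suppose that $u$ and $\tilde u$ have the same triple. Their transforms $w,\tilde w$ are harmonic on the same set $\Omega$, and $(w-\tilde w)_{zz}=0$. Hence $w-\tilde w=h_1(x)z+h_0(x)$, where $h_0,h_1$ are harmonic on $\R^n$. Transforming back gives \eqref{gauge}. Conversely, \eqref{gauge} changes neither the image of $(u_t,x)$ nor the relation \eqref{main}. This proves Theorem \ref{thm:class}.\qed

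\subsection{Exceptional lines}
We now prove Theorem \ref{thm:lines}. For an entire solution, $K(u)$ is the union over $j\ge1$ of the compact sets
$$K_j^+=\{|x|\le j,\ b(x)\le j\},\qquad K_j^-=\{|x|\le j,\ a(x)\ge-j\}.$$
Suppose that $K_j^+$ carries a probability measure $m$ of finite energy in $\R^n$. By \eqref{kernel}, the product of Lebesgue measure on $[j,j+1]$ with $m$ has finite energy in $\R^{n+1}$. This measure is supported in $E^+$, which contradicts Proposition \ref{prop:polar}. So $K_j^+$ is polar, and likewise $K_j^-$. Thus $K(u)$ is a polar $F_\sigma$ set.

Conversely, let $K$ be a polar $F_\sigma$ set. If $K$ is empty, use \eqref{He}. Otherwise write $K=\bigcup_{j\ge1}K_j$ with $K_j$ compact and nonempty, and let $m_j$ be the measure on $K_j$ given by (P5). A potential of a finite measure is finite off its support, so $\supp m_j=K_j$. Take
$$c=1,\qquad\nu^+=\sum_j2^{-j}\,\delta_j\otimes m_j,\qquad\nu^-=0,\qquad\gamma=0.$$
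Then $\nu^+$ is finite and (A1) holds. Moreover $a\equiv-\infty$ and $b(x)=\inf\{j:x\in K_j\}$. Parts (1) and (2) of Lemma \ref{lem:test} give (A2). The corresponding solution has $K(u)=\{b<\infty\}=K$.\qed

\begin{rem}\label{rem:ex}
Let $n=2$. The solution \eqref{Warren} satisfies $u_{tt}^2=u_t^2+|x|^2$ and $b(0)=0$, so its triple is $(0,\delta_0,0)$. The triple $(c,0,\delta_0)$ gives
$$t=cz+\log(|X|+z),\qquad u=\frac c2z^2+\frac c4|x|^2+|X|.$$
For $c>0$ the first relation implies $|z|\le C(1+|t|+|x|)$, so $0<u\le C(1+t^2+|x|^2)$. The existence of a non-quadratic solution on $\C^2$ with this growth is due to Hu and Sheng \cite[Appendix C]{HS}.
\end{rem}

\begin{rem}
The surjectivity of $u_t(\cdot,x)$ in the Liouville argument cannot be replaced by the completeness of the metrics $u_{tt}(t,x)\,dt^2$. Indeed, $\sqrt{u_{tt}}\,dt=\sqrt V\,dz$. For $n\ge3$ and the triple $(1,\delta_0,0)$, all of these metrics are complete, while $u_{tt}$ is not constant.
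\end{rem}

\section{Proof of Theorem \ref{thm:liou} (Liouville)}\label{sec:liou}

Suppose that $u$ is not of the form \eqref{He}. Then $u_{tt}$ is not constant, so $\nu\ne0$ by Theorem \ref{thm:class}. The equation and the hypotheses are unchanged if we reflect in $t$, translate in $x$, or subtract a multiple of $t$. We may therefore assume that $b(0)=0$. In particular,
\begin{equation}\label{axis}
u(t,0)\le u(0,0)\qquad\text{for }t\ge0.
\end{equation}
Fix $\delta\in(0,1/2)$ such that $a<0$ on $\overline{B_\delta}\subset\R^n$.

\medskip
\textbf{Step 1 (averaging in $z$).} By Proposition \ref{prop:polar}, $T$ is superharmonic near $[1,2]\times\overline{B_\delta}$. Let $\mu=-\Lap T$. Choose $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and $\int\chi=1$, and set
$$f(x)=\int T(z,x)\chi(z)\,dz,\qquad x\in B_\delta.$$
By (P1), $f\in L^1(B_\delta)$. For $\psi\in C_c^\infty(B_\delta)$,
$$\Big|\int f\Delta\psi\,dx\Big|=\Big|\int\chi\psi\,d\mu+\iint T\chi''\psi\,dz\,dx\Big|\le C\sup|\psi|.$$
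So $\Delta f$ is a finite signed measure on $B_\delta$. Almost everywhere in $B_\delta$, the function $f$ is then the sum of a harmonic function and the potential in $\R^n$ of a finite signed measure. The mean of $k(|\cdot-y|)$ over $B_\rho$ is at most $Ck(\rho)$, uniformly in $y$. Hence there is $C_0>0$ such that
\begin{equation}\label{mean}
\frac1{|B_\rho|}\int_{B_\rho}f\le C_0k(\rho)\qquad\text{for }0<\rho<\delta/2.
\end{equation}

\medskip
\textbf{Step 2 (a nearby line with larger slope).} Let
$$A=1+\max_{\overline{B_\delta}}\big(|u(0,\cdot)|+|u_t(0,\cdot)|\big).$$
Given a large $t$, define $\tau$ and $\rho$ by
$$\tau=\frac t{8A}=C_0k(\rho).$$
Then $\tau\ge1$ and $\rho<\delta/2$. By \eqref{mean}, there are $x\in B_\rho$ and $z\in(1,2)$ with $T(z,x)\le\tau$. This means that $u_t(\tau,x)\ge z>1$. By convexity in $t$,
$$u(t,x)\ge u(\tau,x)+(t-\tau)\ge-2A\tau+t-\tau.$$
Together with \eqref{axis}, this gives
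$$u(t,x)-u(t,0)\ge t-4A\tau=t/2.$$

\medskip
\textbf{Step 3 (conclusion).} Since $|x|<\rho$, we have $L_1(t)\ge t/(2\rho)$, where $k(\rho)=t/(8AC_0)$. So there is $\kappa>0$ such that, for all large $t$,
$$L_1(t)\ge e^{\kappa t}\quad(n=2),\qquad L_1(t)\ge\kappa\,t^{1+\frac1{n-2}}\quad(n\ge3).$$
This contradicts the hypothesis.\qed

\section{Proof of Theorem \ref{thm:sharp} (Sharpness of the growth rates)}\label{sec:sharp}

\textbf{The case $n=2$.} The equation is invariant under $u\mapsto u(\ep t,x/\ep)$. Applying this to \eqref{Warren} gives a solution with $|\nabla u|=2\ep^{-2}|x|e^{\ep t}$.

\medskip
\textbf{The case $n\ge3$.} Let $\Sigma=\{(s,0):s\ge0\}$. Take $c=1$, $\nu^-=0$ and $\gamma=-1$, and let $\nu^+$ be the measure on $\Sigma$ with
$$\nu^+\big([0,s]\times\{0\}\big)=(1+s)^{n-2},\qquad s\ge0.$$
It has a unit atom at the origin and density $(n-2)(1+s)^{n-3}$ for $s>0$, so $V$ is finite off $\Sigma$. The triple is admissible by Lemma \ref{lem:test}. Let $u$ be the solution constructed in Section \ref{sec:construct}. It is not of the form \eqref{He}, since $\nu\ne0$.

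Fix $R$. Below, $C$ depends only on $u$ and $R$. By continuity it suffices to estimate $\nabla u$ for $0<|x|\le R$. Set
$$I=\int_{-1}^zV(s,x)\,ds,\qquad J=\Big|\int_{-1}^z(z-s)\nabla V(s,x)\,ds\Big|.$$
By \eqref{t} and $V\ge1$, we have $|z+1|\le|I|\le|t|+C$. By \eqref{leg} and \eqref{w}, we have $|\nabla u|\le J+C(1+|z|)$. It therefore suffices to prove that
\begin{equation}\label{goal}
J\le C(1+|I|)^{\frac{n-1}{n-2}}.
\end{equation}
For $X=(s,x)$ and $Y\in\Sigma$ we have
\begin{equation}\label{gradG}
|\nabla G(X-Y)|=(n-1)\frac{|x|}{|X-Y|^2}\,G(X-Y)\le\frac{n-1}{|X-Y|}\,G(X-Y).
\end{equation}

Suppose first that $z\le-1$. For $s\le-1$ we have $V(s,x)\le V(-1,0)$, and the equality in \eqref{gradG} gives $|\nabla V(s,x)|\le Cs^{-2}$. Hence $J\le C|z|$, and \eqref{goal} follows.

Now let $z>-1$, and let $d$ be the distance from $(z,x)$ to $\Sigma$. Every point $(s,x)$ with $s\le z$ is at distance at least $d$ from $\Sigma$. So \eqref{gradG} gives
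$$J\le(n-1)\frac{1+z}d\,I,$$
and \eqref{goal} will follow from
\begin{equation}\label{last}
\Big(\frac{1+z}d\Big)^{n-2}\le C(1+I).
\end{equation}
If $z\ge0$, then $d=|x|\le R$. For each $\sigma\in[0,z]$, the interval $[\sigma-1,\sigma]$ lies in $[-1,z]$. Hence, by \eqref{kernel},
$$I\ge\nu^+\big([0,z]\times\{0\}\big)\int_0^1G(s,x)\,ds\ge C^{-1}(1+z)^{n-2}d^{2-n}.$$
If $-1<z<0$, then $d=|(z,x)|$, and \eqref{last} is trivial for $d\ge1/2$. For $d<1/2$, the interval $[z-d,z]$ lies in $[-1,z]$, and the atom alone gives $I\ge d(2d)^{1-n}$. This proves \eqref{last}.\qed

\section{Proof of Theorem \ref{thm:reg} (Regularity)}\label{sec:reg}

In Steps 1--3 we assume that $u(\cdot,x_0)$ is not affine on any nontrivial interval with endpoint $t_0$.

\medskip
\textbf{Step 1 (the local transform).} Fix a small interval $[t_-,t_+]$ with $t_0$ in its interior, and let $[z_-,z_+]$ be the subdifferential of the convex function $u(\cdot,x_0)$ at $t_0$. For $x$ near $x_0$, define
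$$w(z,x)=\max_{t\in[t_-,t_+]}\big(zt-u(t,x)\big).$$
Define $w^\ep$ in the same way from the mollification $u^\ep$. By assumption, $t_0$ is the only maximizer when $(z,x)\in[z_-,z_+]\times\{x_0\}$. By compactness, this segment has a convex open neighborhood $W$ on which all maximizers lie in $(t_-,t_+)$, both for $u$ and for $u^\ep$ with $\ep$ small.

\medskip
\textbf{Step 2 ($w$ is harmonic).} By Lemma \ref{lem:leg} and \eqref{moll}, $\Lap w^\ep\le0$ on $W$. Since $w^\ep\to w$ uniformly, $w$ is superharmonic.

Next, let a quadratic polynomial $P$ touch $w$ from above at $(z_1,x_1)\in W$. We claim that $\Lap P\ge0$. The function $w$ is convex in $z$, so $P_{zz}\ge0$. Adding $\eta(z-z_1)^2$, and letting $\eta\to0$ at the end, we may assume that $P_{zz}>0$. Let $t_1$ be a maximizer at $(z_1,x_1)$. Then $zt_1-u(t_1,x_1)\le P(z,x_1)$ for $z$ near $z_1$, with equality at $z_1$. Hence $t_1=P_z(z_1,x_1)$.

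Let $P^*$ be the transform of $P$. For $(t,x)$ near $(t_1,x_1)$, the solution $z$ of $P_z(z,x)=t$ is near $z_1$, and
$$u(t,x)\ge zt-w(z,x)\ge zt-P(z,x)=P^*(t,x),$$
with equality at $(t_1,x_1)$. Since $P^*_{tt}>0$, we get $Q(P^*)\le1$, and \eqref{leg} proves the claim. Thus $w$ is also subharmonic, and so it is harmonic on $W$.

\medskip
\textbf{Step 3 (inverting the transform).} Since $w$ is differentiable, the maximizer at $(z,x)\in W$ is $w_z(z,x)$. In particular, $w_z(z,x_0)=t_0$ only if $z\in[z_-,z_+]$. The set $W$ contains a strictly larger vertical segment, so $w_{zz}\not\equiv0$. As $w_{zz}$ is nonnegative and harmonic, the strong maximum principle gives $w_{zz}>0$ on $W$.

Hence $\Phi(z,x)=(w_z,x)$ is an analytic diffeomorphism from a neighborhood of $(z_-,x_0)$ onto a neighborhood of $(t_0,x_0)$. Since $u\circ\Phi=zw_z-w$, the function $u$ is analytic near $(t_0,x_0)$.

\medskip
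\textbf{Step 4 ($C^1$ solutions).} It remains to rule out affine segments when $u\in C^1$. Suppose, after a translation, that $u(t,0)$ is affine for $|t|\le\delta$. For each $e\in\R^n$, the function
$$t\mapsto e\cdot\nabla u(t,0)=\lim_{r\to0^+}\frac{u(t,re)-u(t,0)}r$$
is convex on $[-\delta,\delta]$. Using both $e$ and $-e$, we see that it is affine. Therefore
$$\ell(t,x)=u(t,0)+x\cdot\nabla u(t,0)$$
is a polynomial for $|t|\le\delta$, with $\ell_{tt}=\Delta\ell=0$.

Let $\eta>0$. Since $u\in C^1$, there is $r>0$ such that $|u-\ell|<\eta r$ on the cylinder $\{|t|\le\delta,\ |x|\le r\}$. Let
$$\varphi=\ell+\eta r\Big(\frac{t^2}{\delta^2}+\frac{|x|^2}{r^2}\Big).$$
Then $u-\varphi$ is negative on the boundary of the cylinder and zero at its center, so it has an interior maximum. The subsolution property gives
$$1\le Q(\varphi)\le\varphi_{tt}\,\Delta\varphi=\frac{4n\eta^2}{\delta^2},$$
which is false for small $\eta$.\qed

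\end{document}
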